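\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{pro}[lemm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\CH}{\mathbb{C}\mathbf{H}^m}
\newcommand{\EM}{\mathbb{E}}
\newcommand{\UM}{\mathbb{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\avg}{avg}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Riemannian rigidity of complex hyperbolic space]{Rigidity at infinity for complex hyperbolic space without K\"ahler or spin assumptions}
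\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Riemannian manifold that approaches complex hyperbolic space fast enough, and has at least its scalar curvature, has at least its volume. Equality holds only for the model. This is true in every dimension and for every topology, and it extends to a positive mass theorem at half the rate of decay. An exact K\"ahler form forces the volumes to agree, so the theorem of Boualem and Herzlich on the ball is a special case.
\end{abstract}

\maketitle

\section*{Introduction.}

{\flushleft\it Motivations}. -- M.~Herzlich \cite{H} for odd $m$, and H.~Boualem and M.~Herzlich \cite{BH} for even $m$, showed that a K\"ahler metric on the ball with $\Scal\geq-4m(m+1)$ is complex hyperbolic as soon as it approaches $\CH$ at an exponential rate greater than $2m+2$. M.~Listing \cite{L} allowed almost Hermitian metrics, under a stronger curvature bound involving $\nabla J$. D.~Maerten and V.~Minerbe \cite{MM} found a positive mass theorem behind the K\"ahler case. These results require an almost complex structure, and a topological condition that provides spinors. We show here that both can be replaced by a condition on the volume.

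\medskip

{\flushleft\it Notations}. -- Throughout, $n=2m\geq4$ and $\lambda=2(m+1)$. The metric $g_0$ of $\CH$ has sectional curvatures in $[-4,-1]$, Ricci tensor $-\lambda g_0$ and scalar curvature $s_0=-n\lambda$. We write $r$ for the distance to a base point, $B_r$ for the balls centred there, and $\log_q=\exp_q^{-1}$. Scalar curvatures are also denoted by $s$, and $\Delta=\dive\nabla$. The sum of the singular values of a linear map $L$ is $|L|_1$. Degrees are taken modulo $2$.

A complete connected Riemannian manifold $(M^n,g)$ is {\sl asymptotic to $\CH$ of order $\tau$} if
\begin{enumerate}
\item[{\bf(i)}] the complement of a compact subset of $M$ is identified, by a given diffeomorphism, with the exterior of a ball in $\CH$;
\item[{\bf(ii)}] the tensor $h=g-g_0$ satisfies $|h|+|\nabla^{g_0}h|=O(e^{-\tau r})$.
\end{enumerate}
Let $M_r\subset M$ be the compact region bounded by $\partial B_r$. If $\tau>2m$, the {\sl relative volume}
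\[ \mathrm{RV}(g)=\lim_{r\to\infty}\big(\Vol_gM_r-\Vol_{g_0}B_r\big) \]
exists. Our result is the following.

\smallskip

{\flushleft\bf Theorem}. {\sl Let $(M,g)$ be a Riemannian manifold asymptotic to $\CH$ of order $\tau>2m$, with $\Scal_g\geq-4m(m+1)$. Then $\mathrm{RV}(g)\geq0$. If $\mathrm{RV}(g)=0$, then $(M,g)$ is isometric to $\CH$.}

\smallskip

{\flushleft\bf Corollary}. {\sl Suppose in addition that $g$ is almost K\"ahler, that its fundamental form $\omega$ is exact, and that $|\omega-\omega_0|=O(e^{-\tau r})$, where $\omega_0$ is the K\"ahler form of $g_0$. Then $(M,g)$ is isometric to $\CH$, and biholomorphically so if $g$ is K\"ahler.}

\medskip

Closed $2$-forms on the ball are exact, so this contains the main theorem of \cite{BH}. At slower rates the volume has to be corrected by a boundary term. Put $\UM(h)=\dive_{g_0}h-d\tr_{g_0}h$ and
\[ \mass(r)=\int_{\partial B_r}\UM(h)(\partial_r)\,dA_{g_0}+2\lambda\big(\Vol_gM_r-\Vol_{g_0}B_r\big). \]
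The integral tends to zero when $\tau>2m$, so the next statement implies the Theorem.

\smallskip

{\flushleft\bf Theorem} (technical version). {\sl Let $(M,g)$ be a Riemannian manifold asymptotic to $\CH$ of order $\tau>m$, with $s\geq s_0$. Then $\mass=\lim\mass(r)$ exists in $[0,+\infty]$, and
\[ \mass\ \geq\ 2\lambda\int_M\Big(1-e^{-(s-s_0)/(2\lambda)}\Big)\,dv_g . \]
If $\mass=0$, then $(M,g)$ is isometric to $\CH$.}

\medskip

{\flushleft\it Remarks}. 1.-- The manifold need not be spin, or even orientable. The condition $\tau>m$ is the one that makes $h$ square integrable.

2.-- Rigidity fails without the condition on the volume. By J.~Corvino's theorem \cite{C}, a compactly supported deformation can raise the scalar curvature in any domain where $\nabla^2u-(\Delta u)g-u\Ric=0$ has no nonzero solution. For $g_0$, a solution has $\nabla^2u=cu\,g_0$ with a constant $c\neq0$. All planes containing $\nabla u$ then have the same curvature, which forces $u=0$.

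3.-- The quantity $\mass$ is the complex analogue of the volume-renormalized mass of Dahl, Kr\"oncke and McCormick \cite{DKM}. In the real hyperbolic setting they proved positivity near the model, and on $\RM^3$ by means of \cite{BC}. Local rigidity under a volume constraint is studied in \cite{DK}. The expression of that mass as a limit of volume differences of closed manifolds appears in \cite{RV}. For $m=2$, Seiberg--Witten theory gives a volume comparison on closed ball quotients \cite{LeB} and a rigidity theorem for Einstein metrics \cite{Ro}.

4.-- Section 1 uses the dimension descent of Schoen and Yau \cite{SY} with Gromov's $\mu$-bubbles \cite{G}. Singular sets are handled by adapting ideas of \cite{LUY,BHHSZ,BW}; see also \cite{WWXZ}. The barycentres of section 2 are inspired by Besson, Courtois and Gallot \cite{BCG}, and the functional estimated there is essentially the expander entropy of \cite{FIN}.

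\smallskip

{\flushleft\it Contents of the note}. In section 1 we show that a harmonic oscillator built from a map of odd degree is never positive. Its ground states take the place of harmonic spinors. In section 2 they are used to compare a closed manifold with a ball quotient that it dominates. Section 3 transplants $M$ into large ball quotients and treats the case of equality.

\section{The oscillator and its lowest eigenvalue}

For a function $V>0$ on a Riemannian manifold, put
\[ S_V=s-4V^{-1/2}\Delta V^{1/2},\qquad \Delta_V=V^{-1}\dive(V\nabla\,\cdot\,). \]
If $Q$ is smooth and $-4\Delta+s-Q\geq0$ on $C^\infty_c$, then $S_V\geq Q$ for some smooth $V>0$. One takes for $V^{1/2}$ the first eigenfunction on closed components, and a positive solution obtained by exhaustion on the others \cite{FS}.

\begin{pro}\label{osc}
Let $N^k$ be a Riemannian manifold without boundary, possibly incomplete or disconnected. Let $v:N\to\RM^k$ be smooth, proper and of odd degree, with $|dv|=o(|v|^2)$ at infinity. There are no smooth $V>0$ and $\eps\in(0,\frac14]$ such that
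\begin{equation}\label{hyp}
S_V+(1-\eps)|v|^2-2|dv|_1\geq\eps .
\end{equation}
\end{pro}

\begin{proof}
For $k=0$ the set $N$ is nonempty and \eqref{hyp} reads $0\geq\eps$. We show that a counterexample in dimension $k$ yields one in dimension $k-1$.

After halving $\eps$, \eqref{hyp} also holds for small translates of $v$. Write $v=(v_1,v')\in\RM\times\RM^{k-1}$. Choose $L$ large, so that $|dv|_1\leq\eps L^2/72$ on $\{L/2\leq|v|\leq5L\}$ and $\pm5L/2$ are regular values of $v_1$. For $c\in[0,1)$, let $\vartheta_c$ be a smooth nonincreasing function, equal to $1$ on $[0,L]$ and to $c$ exactly on $[2L,\infty)$, with $|\vartheta_c'|\leq2/L$.

\smallskip
{\it The hypersurface}. Let $b=v_1\vartheta_c(|v_1|)^{-2}$ with $c>0$. Among the subsets of the relatively compact set $O=\{|v_1|<3L,\ |v'|<3L\}$, let $E$ minimize
\[ \int_{O\cap\partial^*E}V-\int_EbV . \]
By standard regularity theory \cite{Ma}, $\partial E$ is smooth in $O$ outside a closed set of Hausdorff dimension at most $k-8$, which is empty if $k<8$.

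Cover $F_\pm=\{v_1=\pm5L/2,\ |v'|\leq5L/2\}$ by finitely many small balls contained in $O\cap\{\pm v_1>2L\}$. On such a ball $B$, take a radial field $X$ with $|X|\leq1$ which is the unit normal on $\partial B$. Adding $B$ to $E$ raises the weighted perimeter by at most $\int_{B\setminus E}\dive(VX)$, whereas $|b|\geq2L/c^2$ on $B$. For small $c$, therefore, $E$ contains a neighbourhood of $F_+$. In the same way it misses a neighbourhood of $F_-$.

Now translate $v'$ by a small generic vector, keeping $E$ fixed. Let $\cS$ be the singular part of the compact set $\partial E\cap\{|v_1|\leq5L/2,\ |v'|\leq2L\}$. Let $\Sigma$ be the set of its regular points with $|v'|<2L$. By genericity $v'\neq0$ on $\cS$, and $\{v'=0,\ |v_1|\leq5L/2\}$ is a compact curve transverse to $\Sigma$. This curve has an odd number of endpoints on $F_+$ and the others on $F_-$. Hence $v'|_\Sigma$ has an odd number of zeros, all nondegenerate.

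Let $\nu$ be the outer normal of $E$ and $V=e^{-\phi}$. The first variation gives $H-\partial_\nu\phi=b$, where $H$ is the mean curvature. The Gauss equation then gives
\[ 2\big(|\mathrm{II}|^2+\Ric(\nu,\nu)+\nabla^2\phi(\nu,\nu)\big)=S_V-S_V^\Sigma+|\mathrm{II}|^2+b^2 . \]
With $Q=S_V+b^2+2\partial_\nu b$, the second variation thus implies
\begin{equation}\label{stab}
\int_\Sigma\big(2|\nabla\zeta|^2+S^\Sigma_V\zeta^2\big)V\geq\int_\Sigma Q\zeta^2V\qquad\forall\,\zeta\in C_c^\infty(\Sigma).
\end{equation}
The map $\hat v=v'\vartheta_0(|v'|)^{-2}$, restricted to $\Sigma$, satisfies
\begin{equation}\label{slice}
Q+(1-\tfrac\eps2)|\hat v|^2-2|d\hat v|_1\geq\eps .
\end{equation}
Where $|v|\leq L$, this follows from \eqref{hyp} and $|\partial_\nu v_1|+|d(v'|_\Sigma)|_1\leq|dv|_1$. Elsewhere $S_V+(1-\frac\eps2)|v|^2\geq\eps+\eps L^2/2$. Each of $z=v_1$ and $z=v'$ has been multiplied by a factor $a\geq1$, equal to $1$ if $|z|\leq L$, and $|d(az)|_1\leq9a^{3/2}|dz|_1$. Therefore
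\[ (1-\tfrac\eps2)(a^2-1)|z|^2-2|d(az)|_1\geq\tfrac12(a^2-1)L^2-\tfrac\eps4a^2L^2\geq-\tfrac\eps4L^2 , \]
and \eqref{slice} follows by addition. If $\cS$ is empty, \eqref{stab} and \eqref{slice} make $(\Sigma,\hat v)$ a counterexample.

\smallskip
{\it The singular set}. Suppose $\cS\neq\emptyset$ and put $l=k-1\geq7$. Let $e$ be the product of $v'$ by a smooth positive function, with $|e|\leq1$, and $|e|=1$ near $\cS$. Put $C_0=2\sup_\Sigma|de|_1$ and $\Lambda=2C_0^2+1$. Fix $\gamma>0$ with $\gamma+3\gamma^2+2C_0\gamma\leq\eps/2$.

As $\dim\cS\leq l-7$, we can cover $\cS$ by finitely many balls $B(p_j,r_j)$, $p_j\in\cS$, with $\sum r_j^{l-6}$ as small as we wish. Let $d_j$ be the distance to $p_j$ in $N$. Since $H$ is bounded, on $\Sigma$ we have
\[ \Delta_Vd_j^{3-l}\leq-(l-3)\,d_j^{1-l}\,(1-Cd_j) \]
for small $d_j$. Take a cut-off $\chi$ at a fixed small radius, and set
\[ G=\gamma^2+\sum r_j^{l-6}\chi(d_j)\,d_j^{3-l},\qquad w=\sqrt G . \]
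If $\sum r_j^{l-6}$ is small enough, then $-\Delta_VG\geq2\Lambda(G-\gamma^2)-\gamma^3$, and $|e|=1$ wherever $w\geq2\gamma$.

On $B(p_j,3r_j)$ we have $w\geq r_j^{-3/2}/C$, which is much larger than $1/r_j$. Smoothing $\min\{1,\min_j(d_j/r_j-1)_+\}$ therefore gives a function $\vartheta$ with values in $[0,1]$, zero near $\cS$, equal to $1$ where $w\leq2\gamma$, and such that $|\nabla\vartheta|\leq w/16$. On $\Sigma'=\Sigma\cap\{\vartheta>0\}$ define
\[ \tilde w=w\vartheta^{-2},\qquad\tilde v=\hat v+\tilde w\,e . \]
The set $\Sigma'$ is relatively compact in the regular part of $\partial E$. The map $\tilde v$ is proper, and $|d\tilde v|=O(|\tilde v|^{3/2})$ at infinity. It is a positive multiple of $v'$, whose zeros on $\Sigma$ all lie in $\Sigma'$, so it has odd degree.

Add to \eqref{stab} twice the inequality $\int|\nabla\zeta|^2V\geq-\int w^{-1}(\Delta_Vw)\zeta^2V$. The left side becomes $\int4|\nabla u|^2+s_\Sigma u^2$, with $u=\zeta\sqrt V$. Hence some weight $V'$ on $\Sigma$ satisfies
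\[ S_{V'}\geq Q-G^{-1}\Delta_VG+2|\nabla\log w|^2 . \]
Moreover
\[ 2|\nabla\tilde w|\leq2\tilde w|\nabla\log w|+\tfrac14\tilde w^2\leq2|\nabla\log w|^2+\tfrac34\tilde w^2 . \]
Together with \eqref{slice}, this gives
\[ S_{V'}+(1-\tfrac\eps2)|\tilde v|^2-2|d\tilde v|_1\geq\eps-G^{-1}\Delta_VG+\big(\tfrac78|e|^2-\tfrac34\big)\tilde w^2-C_0\tilde w . \]
Where $w\geq2\gamma$, the right side is at least $\eps+\Lambda-\gamma-2C_0^2$. Elsewhere it is at least $\eps-\gamma-3\gamma^2-2C_0\gamma$. So $(\Sigma',V',\tilde v)$ satisfies \eqref{hyp} with $\eps/2$.
\end{proof}

\section{The barycentre map and its blow-up}

In this section $X=\CH/\Gamma$ is a closed ball quotient and $Y^n$ is a closed connected Riemannian manifold. We are given a smooth map $f_0:Y\to X$ of odd degree, surjective on fundamental groups. It lifts to an equivariant map $f_0:\tY\to\CH$ on the induced $\Gamma$-cover. We also fix $\delta\in(0,1]$ and a smooth vector field $Z$ on $X$ with $\nabla Z\geq-\delta/2$ as a quadratic form. The parameter $t>0$ will tend to zero.

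Let $\Psi(d)=4\log\cosh(d/2)$, so that $\Psi'=2\tanh(d/2)=\Psi''\sinh d$. For $q,y\in\CH$ at distance $d$, put
\[ w(q,y)=\Psi'(d)\,d^{-1}\log_qy,\qquad H=-\nabla_qw=\nabla^2_q\Psi(d). \]
Up to an isometry, the differential of $q\mapsto w(y,q)\in T_y\CH$ is a symmetric endomorphism $A$ of $T_q\CH$. On the radial line, on its complex orthogonal, and on its image by $J$, the eigenvalues are respectively
\[ H=\Psi''\cdot\Big(1,\ \cosh d,\ \frac{\cosh2d}{\cosh d}\Big),\qquad A=\Psi''\cdot\Big(1,\ 1,\ \frac1{\cosh d}\Big). \]
In particular $w$, $H$ and $A$ are bounded, and Lipschitz in $y$. Set $\cR=2H-\Psi''-A^2/\Psi''$. Then $\cR\geq0$, and $\cR=(0,d^2,4d^2)+O(d^4)$. For symmetric $P\geq0$ with eigenvalues $p_i$ and unit eigenvectors $z_i$, we have $|AP|_1\leq\sum p_i|Az_i|$, whence
\begin{equation}\label{gain}
2\la H,P\ra-2|AP|_1\geq\la\cR,P\ra .
\end{equation}

Let $f:\tY\to\CH$ be an equivariant $C^1$ map. For $y\in\CH$ put $v_y=t^{-1}w(y,f(\cdot))$, and let $\mu(y)$ be the bottom of the spectrum of
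\[ -4\Delta+s+|v_y|^2-2|dv_y|_1\quad\text{on }L^2(\tY). \]

\begin{lemm}
One has $\mu(y)\leq0$. If $4t^{-2}+\min s>0$, then $\mu(y)$ is a simple isolated eigenvalue.
\end{lemm}

\begin{proof}
By $C^1$ approximation, we may take $f$ smooth in proving the first claim. The map $v=v_y+\eps\log_yf$ is proper, Lipschitz and of odd degree, and
\[ (1-\eps)|v|^2-2|dv|_1\geq|v_y|^2-2|dv_y|_1-C\eps . \]
So $\mu(y)>0$ would contradict Proposition \ref{osc} for small $\eps$. The second claim holds because $|v_y|^2-2|dv_y|_1$ tends to $4t^{-2}$ at infinity.
\end{proof}

Let $u_y>0$ be the normalized ground state. Put
\[ \rho(x,y)=u_y(x)^2,\qquad V(x)=\int_{\CH}\rho(x,y)\,dy . \]
Then $\rho$ is $\Gamma$-invariant, and unfolding gives $\int_YV=\Vol X$. The potentials are uniformly bounded. By Harnack's inequality and interior estimates, $\nabla_x\log\rho$ is bounded in $C^\alpha$, uniformly in $y$. Thus $V$ is $C^1$ and we may differentiate under the integral sign. We write $\EM$ for the mean with respect to the probability measure $\rho(x,y)\,dy/V(x)$.

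\begin{lemm}
For every small $t$, the map $f$ can be chosen so that, for all $x$,
\begin{equation}\label{bar}
\EM\,w(f(x),y)+t\delta\log_{f(x)}f_0(x)-tZ(f(x))=0 .
\end{equation}
\end{lemm}

\begin{proof}
Given $f$ and $x$, consider the vector field
\[ q\longmapsto\EM\,w(q,y)+t\delta\log_qf_0(x)-tZ(q). \]
Its covariant derivative is at most $-t\delta/2$. It points inwards outside the ball of radius $D=(2+t\sup|Z|)/(t\delta)$ about $f_0(x)$. So it has a unique zero $Tf(x)$, which lies in that ball.

Write $f=\exp_{f_0}\upsilon$, and consider the closed convex set of $C^1$ sections $\upsilon$ over $Y$ with $|\upsilon|\leq D$ and $|\nabla\upsilon|\leq\Lambda$. For fixed $t$ and large $\Lambda$, the potentials and $\mu$ are $O(\Lambda)$. Harnack's inequality and the gradient estimate on balls of radius $\Lambda^{-1/2}$ give $|\nabla_x\log\rho|=O(\sqrt\Lambda)$. By the implicit function theorem $|d(Tf)|=O(\sqrt\Lambda)$. Hence $T$ preserves our convex set if $\Lambda$ is large, and its image is bounded in $C^{1,\alpha}$.

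Convergence of $f$ in $C^1$ implies convergence of each $u_y$ in $L^2$, and therefore of $\rho$ in $L^1$ modulo $\Gamma$. With the $C^{1,\alpha}$ bound, this shows that $T$ is continuous. Schauder's theorem gives a fixed point.
\end{proof}

We fix such a map $f$ for each $t$. Write $df=Pe$, where $e$ is a linear isometry and $P\geq0$ is symmetric on $T_{f(x)}\CH$, so that $\tr P=|df|_1$. From now on $w$, $H$, $A$ and $\cR$ are evaluated at $(f(x),y)$. Put
\[ \sigma=\nabla_x\log(\rho/V),\qquad\xi=e\sigma-w/t,\qquad I(V)=\int_Y|\nabla V|^2/V, \]
and let $N=|d(\log_{f(x)})\circ df_0|_1$. Note that $N\leq|df_0|_1$.

\begin{lemm}\label{fund}
One has
\begin{multline}\label{star}
I(V)+\int_YV\Big(s+\EM|\xi|^2+\tfrac1t\la\EM\cR,P\ra+2\la\delta+\nabla Z,P\ra-2\delta N\Big)\\ \leq\int_X\mu\leq0 .
\end{multline}
Moreover, the function
\[ \mathcal D=|\nabla V|^2/V+V\big(\tr P+\EM|\xi|^2+\EM|\mu|+\tfrac1t\EM|w|^2\big) \]
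is bounded in $L^1(Y)$ as $t\to0$.
\end{lemm}

\begin{proof}
Unfolding the Rayleigh quotients gives
\[ \int_X\mu=I(V)+\int_YV\Big(s+\EM|\sigma|^2+t^{-2}\EM|w|^2-\tfrac2t\EM|AP|_1\Big). \]
Let $H_0\geq1$ be the Hessian of $\frac12d(\cdot,f_0(x))^2$ at $f(x)$. Differentiating \eqref{bar} yields
\begin{equation}\label{diff}
(\EM H+t\delta H_0+t\nabla Z)P=\EM(w\otimes e\sigma)+t\delta\,d(\log_{f(x)})\,df_0\,e^{-1}.
\end{equation}
Now $|\sigma|^2+t^{-2}|w|^2=|\xi|^2+\frac2t\la w,e\sigma\ra$. The trace of \eqref{diff} and \eqref{gain} give \eqref{star}.

Since $\int_YV\EM|\mu|=-\int_X\mu$, \eqref{star} bounds every term of $\mathcal D$ but the last. By \eqref{bar}, $t\delta H_0\leq t\delta(1+2d(f,f_0))\leq2\EM|w|+Ct$. So \eqref{diff} can be written
\begin{equation}\label{cov}
\big(1+O(\EM|w|+t)\big)P=\tfrac1t\EM(w\otimes w)+\EM(w\otimes\xi)+O(t).
\end{equation}
Its trace gives $\frac1t\EM|w|^2\leq C(\tr P+t\EM|\xi|^2+t)$.
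\end{proof}

In particular $\int_YV\EM|w|\to0$. As $\int_{\tY}\rho\,dx=1$, it follows that
\begin{equation}\label{push}
f_*(V\,dx)\longrightarrow dv_{g_0}\quad\text{weakly, on $X$ and on $\CH$.}
\end{equation}

It remains to bound the curvature term of \eqref{star} from below. Let $K$ be the bilinear form on symmetric endomorphisms determined by
\[ K(z\otimes z,z'\otimes z')=-\sec(z,z')\,|z\wedge z'|^2 , \]
where $\sec$ is the sectional curvature of $g_0$. It is nonnegative on pairs of nonnegative endomorphisms, and $\la\cR,P\ra=K(w\otimes w,P)+O(|w|^4|P|)$.

The case of equality will require one more datum. Let $\beta\geq0$ be a uniformly continuous $\Gamma$-invariant function on $\tY\times\CH$, such that $\nabla Z(q)\geq\beta(x,q)$ wherever $\beta(x,q)>0$. The pair $(V,f)$ does not depend on $\beta$. At $(x,f(x))$ define
\[ B=\delta+\mathrm{sym}\nabla Z-\beta\geq\delta/2,\qquad G=V\big(\tfrac1t\la\EM\cR,P\ra+2\la B,P\ra\big)\geq0 . \]
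Call $x$ {\sl $\Lambda$-good} if $\Lambda^{-1}\leq V(x)\leq\Lambda$ and the average of $\mathcal D$ is at most $\Lambda$ on every ball centred at $x$ of radius at most $1$.

\begin{lemm}\label{blow}
Let $t\to0$ along a sequence, and let $x_t$ be $\Lambda$-good. After passing to a subsequence, the following holds in suitable normal coordinates at $x_t$, dilated by $t^{-1/2}$.
\begin{enumerate}
\item[(a)] $V$ tends to a constant $V_0\in[\Lambda^{-1},\Lambda]$ in $L^{n/(n-2)}_{loc}$, and $B$ tends to a constant $B_0$ locally in measure.
\item[(b)] There are a smooth convex function $\varphi$ on $\RM^n$ and a density $\bar\rho=c(y)e^{\la x,y\ra-\varphi(x)}$ such that
\[ \int\bar\rho\,dy=V_0,\qquad\int\bar\rho\,dx\leq1,\qquad\avg_{|x|<r}\Delta\varphi\leq\Lambda^2\quad\forall\,r. \]
\item[(c)] For every $L$,
\[ \liminf\int_{|x|<L}G\geq V_0\int_{|x|<L}\big(K(\nabla^2\varphi,\nabla^2\varphi)+2\la B_0,\nabla^2\varphi\ra\big). \]
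\end{enumerate}
\end{lemm}

\begin{proof}
Multiply distances on $\tY$ and on $\CH$ by $t^{-1/2}$, and $\rho$ by $t^{n/2}$. This does not change $V$, $P$ or $e$. We keep the values of $s$, $\mu$ and $\xi$, and write $W_y=w/\sqrt t$. Then
\begin{align}
2\nabla u_y&=\big(e^{-1}W_y+\sqrt t\,e^{-1}\xi+\nabla\log V\big)u_y,\label{first}\\
4\Delta u_y&=\big(|W_y|^2-2|A_yP|_1+ts-t\mu(y)\big)u_y.\label{second}
\end{align}
On each fixed ball about the origin, the averages of $V\tr P$, $V\EM|W|^2$, $V\EM|\xi|^2$ and $V\EM|\mu|$ are at most $\Lambda$. That of $|\nabla V|^2/V$ is at most $\Lambda t$.

\smallskip
{\it Compactness}. The Poincar\'e inequality on dyadic balls shows that $\sqrt V\to\sqrt{V_0}$ in $H^1_{loc}$, where $V_0=\lim V(x_t)$. For $x,x'$ in a fixed ball we thus have $V\geq V_0/4$ along the segment $[x,x']$, except for a set of pairs whose measure tends to zero. For the other pairs, $d(f(x),f(x'))\leq C\int_{[x,x']}V|df|$, which is bounded in $L^1(dx\,dx')$.

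We can therefore centre unitary normal coordinates on the target at a value of $f$, so that $|f|$ is bounded in $L^1_{loc}$ outside sets of measure tending to zero. For $\phi\in C^1_c$, the function $\min(V,V_0)\phi(f)$ is bounded in $W^{1,1}_{loc}$. So a subsequence of $f$ converges locally in measure to some $F\in L^1_{loc}$. With the uniform continuity of $\beta$ and $\nabla Z$, this proves (a).

Replace $u_y$ by zero when $|\mu(y)|>t^{-1/2}$. This preserves \eqref{first} and \eqref{second}, and removes a mass $O(\sqrt t)$ from $\rho$ over each ball. By \eqref{first}, $\int|\nabla u_y|^2dy$ is bounded in $L^1_{loc}$. As $\|u_y\|_{L^2}\leq1$, the Gagliardo--Nirenberg inequality bounds $u$ in $L^{2+4/n}_{loc}(dx\,dy)$. Let $\bar u$, $\bar\rho$ and $\bar e$ be weak limits of $u$, $\rho$ and $e$.

Clearly $\int\bar\rho\,dx\leq1$. The bound on $V\EM|W|^2$ prevents loss of mass, so $\int\bar\rho\,dy=V_0$. Hence $\bar u\neq0$: otherwise $u$ would tend to zero in $L^1_{loc}$, and so in $L^2_{loc}$. For $\chi\in C_c(\RM^n)$, Rellich's theorem shows that $\int\chi u\,dy$ converges strongly in $L^2_{loc}$, and $\int\chi\rho\,dy$ in $L^1_{loc}$. Since $Wu$ is bounded in $L^2_{loc}$, we can pass to the limit in \eqref{first} and in its product with $u$:
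\begin{equation}\label{lin}
2\nabla\bar u_y=\bar e^{\,T}(y-F)\,\bar u_y,\qquad\nabla_x\bar\rho=\bar e^{\,T}(y-F)\,\bar\rho .
\end{equation}

{\it The form of the limit}. Suppose that $U\geq0$ lies in $W^{1,1}_{loc}$ and that $\nabla U=bU$ with $b\in L^1_{loc}$. The Poincar\'e inequality for $\log(U+\eps)$ shows that either $U=0$, or $U>0$ almost everywhere and $\nabla\log U=b$. Thus $\bar e^{\,T}(y-F)$ is a gradient for a set of $y$ of positive measure. It follows that $\bar e=da$ for a Lipschitz map $a:\RM^n\to\RM^n$, that $\bar e^{\,T}F=\nabla\varphi$ for some $\varphi$, and that
\[ \bar\rho=c(y)e^{\la a(x),y\ra-\varphi(x)},\qquad\bar u^2=c_1(y)e^{\la a(x),y\ra-\varphi(x)} . \]
Since $V_0e^\varphi=\int c(y)e^{\la a,y\ra}dy$, the function $\varphi$ is locally bounded below.

We claim that $a$ is an affine isometry. Use \eqref{second} to compute $\dive(u_y\nabla u_{y'}-u_{y'}\nabla u_y)$, and integrate against $\chi(y)\chi'(y')$. As $|A_y-A_{y'}|=O(\sqrt t)$ on the support, the terms containing $P$ or $\mu$ are $O(\sqrt t\,V(1+\tr P))$. The remaining term is $O(V(\EM|W|^2)^{1/2})$, so it is equi-integrable. In the limit,
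\[ 4\dive(\bar u_y\nabla\bar u_{y'}-\bar u_{y'}\nabla\bar u_y)=\big(|y'-F|^2-|y-F|^2\big)\bar u_y\bar u_{y'} . \]
Put $z=y'-y$, $\bar y=(y+y')/2$ and $U=\bar u_y\bar u_{y'}$, which is locally bounded. By \eqref{lin},
\[ \dive(U\bar e^{\,T}z)=U\la z,\bar y-F\ra,\qquad\nabla U=U\bar e^{\,T}(\bar y-F). \]
Test the first equation against $\zeta/(U+\eps)$, with $\zeta\in C_c^\infty$, and let $\eps\to0$. For a set of $(z,\bar y)$ of positive measure we get, as distributions,
\[ \la\Delta a,z\ra+\la(\bar e\bar e^{\,T}-1)z,\bar y-F\ra=0 . \]
This is polynomial in $(z,\bar y)$, so $\bar e\bar e^{\,T}=1$ and $\Delta a=0$. Then $0=\Delta|da|^2=2|\nabla da|^2$, which proves the claim.

After rotating the source and modifying $c$, we have $a(x)=x$. So $\varphi=\log(V_0^{-1}\int c\,e^{\la x,y\ra}dy)$ is finite, convex and smooth. The probability measure $\bar\rho\,dy/V_0$ has mean $\nabla\varphi=F$ and covariance $\nabla^2\varphi$. Fatou's lemma and the bound on $V\EM|W|^2$ complete (b).

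Finally, \eqref{cov} shows that $P-\EM(W\otimes W)\to0$ locally in measure. For a cut-off $0\leq\chi(y)\leq1$ we have $\EM(W\otimes W)\geq\EM(\chi W\otimes W)$ and $\frac1t\EM\cR\geq\frac1t\EM(\chi\cR)$. Both right sides converge locally in measure. As $\chi$ increases to $1$, their limits increase to $\nabla^2\varphi$ and $K(\nabla^2\varphi,\cdot)$. Fatou's lemma gives (c).
\end{proof}

The Einstein equation for $g_0$ enters through the next lemma.

\begin{lemm}\label{alg}
There is a constant $C_n$ such that, if $B\geq\delta/2$, $Q\geq0$ and $\det Q\geq V>0$, then $K(Q,Q)+2\la B,Q\ra\geq\theta(B,V)$, where
\[ \theta(B,V)=-s_0+2\tr B+2(\lambda+\delta)\log V-C_n|B-\delta|^2 . \]
\end{lemm}

\begin{proof}
Work in an eigenbasis of $Q$, with eigenvalues $q_i$. Let $-k_{ij}\leq-1$ be the sectional curvatures of the coordinate planes, so that $\sum_{j\neq i}k_{ij}=\lambda$. With $\ell(q)=q-1-\log q\geq0$,
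\begin{multline*}
K(Q,Q)+2\la B,Q\ra+s_0-2\tr B-2(\lambda+\delta)\log\det Q\\
=\sum_{i\neq j}k_{ij}\ell(q_iq_j)+2\sum_i\big(\delta\ell(q_i)+(B_{ii}-\delta)(q_i-1)\big).
\end{multline*}
Since $q_i^2=(q_iq_j)(q_iq_k)/(q_jq_k)$, the first sum is at least $c_n\eta^2$, where $\eta=\min(1,\max_i|q_i-1|)$. In the second sum, the terms with $q_i\geq4$ are nonnegative, because $\ell(q_i)\geq(q_i-1)/2$. The others are at least $-3\eta|B-\delta|$.
\end{proof}

\begin{pro}\label{closed}
One has
\begin{multline*}
\limsup_{t\to0}\Big\{I(V)+\int_YV\big(s-s_0+2(\lambda+\delta)\log V-2\delta(N-n)\big)\\
+2\int_YV\beta\,(|df|_1-n)\Big\}\leq4C_n\int_X|\nabla Z|^2 .
\end{multline*}
\end{pro}

\begin{proof}
Put $\Theta=V\theta(B,V)$. We claim that for all $\Lambda$ and $\eps>0$ there is $L$ such that, for small $t$,
\begin{equation}\label{good}
\avg_{B(x,L\sqrt t)}(G-\Theta)\geq-\eps\quad\text{at every $\Lambda$-good point $x$.}
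\end{equation}
If not, Lemma \ref{blow} provides for each integer $L$ a function $\varphi_L$ and constants $V_L$, $B_L$ such that
\begin{equation}\label{bad}
\avg_{|x|<1}\big(K(\nabla^2\psi_L,\nabla^2\psi_L)+2\la B_L,\nabla^2\psi_L\ra\big)\leq\theta(B_L,V_L)-\eps/\Lambda .
\end{equation}
Here $\psi_L(x)$ is $L^{-2}\varphi_L(Lx)$ minus its affine part at the origin. The bound on the averages of $\Delta\psi_L$ makes these convex functions locally bounded. Along a subsequence they converge to a convex function $\psi$, their gradients converge in $L^2_{loc}$, and $(V_L,B_L)\to(V_\infty,B_\infty)$.

Rescale the density of Lemma \ref{blow}(b) in the same way. Its marginals are $V_L\,dx$ and at most $dy$. Given $x$, it has mean $\nabla\psi_L$ and variance $L^{-2}\Delta\psi_L$. Hence $(\nabla\psi)_*(V_\infty dx)\leq dy$. By the area formula, the pointwise (Alexandrov) Hessian $Q$ of $\psi$ satisfies $\det Q\geq V_\infty$ almost everywhere.

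Now $K(Q,Q)=\sum R_{ikjl}Q_{ij}Q_{kl}$, where the constants $R_{ikjl}$ are skew in $(i,k)$ and in $(j,l)$. For smooth $\phi$ and compactly supported $\zeta$, two integrations by parts give
\[ \int\zeta\,K(\nabla^2\phi,\nabla^2\phi)=\int\sum R_{ikjl}\,\zeta_{il}\,\phi_j\phi_k . \]
This integral thus has the same limit along $\psi_L$ as along the mollifications of $\psi$, and so does the linear term of \eqref{bad}. The Hessians of the mollifications are nonnegative and tend to $Q$ almost everywhere. By Fatou's lemma and Lemma \ref{alg}, the lower limit of the left side of \eqref{bad} is at least $\theta(B_\infty,V_\infty)$. This contradiction proves \eqref{good}.

We integrate \eqref{good} in $x$. By the maximal inequality, the points that are not $\Lambda$-good lie in the union of $\{V<1/\Lambda\}$ and a set of measure at most $C/\Lambda$. At those points we use $G\geq0$ and $\Theta\leq C(V+V^p)$, with $1<p<n/(n-2)$. The functions $V+V^p$ form a precompact family in $L^1$, because $I(V)$ is bounded. So the loss from these points tends to zero as $t\to0$ and then $\Lambda\to\infty$. We conclude that $\liminf\int_Y(G-\Theta)\geq0$.

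Insert this in \eqref{star}. We have $\tr B=n\delta+\dive Z-n\beta$ and $|B-\delta|\leq2|\nabla Z|$. The result follows from \eqref{push} and $\int_X\dive Z=0$.
\end{proof}

\section{The mass and the case of equality}

Let $(M,g)$ be as in the technical version of the Theorem. For a small symmetric tensor $k$, the usual expansion of the scalar curvature reads
\begin{multline}\label{exp}
(s_{g_0+k}-s_0)\frac{dv_{g_0+k}}{dv_{g_0}}=\dive_{g_0}\big(\UM(k)+O(|k||\nabla k|)\big)\\
+\lambda\tr k+O(|k|^2+|\nabla k|^2).
\end{multline}
Taking $k=h$, we find for $r'>r$ that
\[ \mass(r')-\mass(r)=\int_{M_{r'}\setminus M_r}(s-s_0)\,dv_g+O(e^{2(m-\tau)r}). \]
So $\mass$ exists in $(-\infty,+\infty]$, and we may assume that it is finite.

Fix a large $R_0$, and extend the chart at infinity to a smooth map $f_0:M\to\CH$ sending $M_{R_0}$ into $\overline B_{R_0}$. Cocompact torsion-free lattices in $PU(m,1)$ exist and are residually finite. For each $R>R_0$, the ball $B_{R+2}$ therefore embeds isometrically in a closed quotient $X$. Let $Y$ be obtained from $X$ by replacing $B_{R+1}$ with $M_{R+1}$.

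Let $\chi=\chi_0(r-R)$ decrease from $1$ to $0$ on $[R,R+1]$. Give $Y$ the metric $g_R$ equal to $g$ on $M_R$, and to $g_0+\chi h$ elsewhere. Extended by the identity, $f_0:Y\to X$ satisfies the assumptions of section 2. We identify $M_R$ with the lift in $\tY$ that $f_0$ maps to $\overline B_R$.

At distance $d$ from $q$, all but one of the singular values of $d(\log_q)$ are at most $d/\sinh d$. Also $df_0$ is almost isometric outside $M_{R_0}$. So there is $d_0$, depending only on $n$, such that $N\leq|df_0|_1-1$ on
\[ \Omega=\{x\in Y\setminus M_{R_0}\ :\ d(f(x),f_0(x))\geq d_0\}. \]
Put $\cE(V)=V\log V-V+1\geq0$.

\begin{lemm}\label{main}
For each $\eps>0$,
\begin{multline*}
\limsup_{t\to0}\Big\{\tfrac12I(V)+(2\lambda-\eps-C\delta)\int_Y\cE(V)+\int_{M_R}(s-s_0)V+2\delta\int_\Omega V\\
+2\int_YV\beta\,(|df|_1-n)\Big\}\leq\mass+C\delta+C\int_X|\nabla Z|^2+o(1).
\end{multline*}
Here $C$ is independent of $R$, $\delta$, $Z$ and $\beta$. The term $o(1)$ tends to zero as $R\to\infty$, uniformly in $\delta$, $Z$ and $\beta$.
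\end{lemm}

\begin{proof}
We shall use $V\leq2\cE(V)+C$, and $|a(V-1)|\leq\eps\cE(V)+C_\eps a^2$ for $|a|\leq1$. Let $D_R=\Vol Y-\Vol X$. Then
\begin{equation}\label{ent}
\int_YV\log V=\int_Y\cE(V)-D_R .
\end{equation}

Apply \eqref{exp} to $\chi h$ and to $h$. This gives
\[ (s_{g_R}-s_0)dv_{g_R}-\chi(s-s_0)dv_g=\big(\dive A'+\UM(h)(\nabla\chi)+O(e^{-2\tau R})\big)dv_{g_0}, \]
where $|A'|=O(e^{-\tau R})$, and $A'$ and the other terms on the right are supported in $\{R\leq r\leq R+1\}$. That annulus has volume $O(e^{2mR})$. Multiply by $V$, integrate the divergence by parts, and use $\tau>m$. We obtain
\begin{multline}\label{ann}
\int_Y(s_{g_R}-s_0)V\geq\int_{M_R}(s-s_0)V+\int\UM(h)(\nabla\chi)\,dv_{g_0}\\
-\tfrac12I(V)-\eps\int_Y\cE(V)-o(1).
\end{multline}
By the coarea formula,
\begin{equation}\label{lim}
2\lambda D_R-\int\UM(h)(\nabla\chi)\,dv_{g_0}=-\int_R^{R+1}\chi'(r)\,\mass(r)\,dr+o(1)=\mass+o(1).
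\end{equation}

Outside $M_{R_0}$, let $j=dv_{g_0}/dv_{g_R}$. There $j-1=O(|\chi h|)$ and $|df_0|_1-n=j-1+O(|\chi h|^2)$. Moreover $D_R=\int_{Y\setminus M_{R_0}}(1-j)+O(1)$. Since $h\in L^2$, it follows that
\begin{equation}\label{en}
D_R+\int_YV(N-n)\leq C+C\int_Y\cE(V)-\int_\Omega V .
\end{equation}
Substitute \eqref{ent}--\eqref{en} in Proposition \ref{closed}.
\end{proof}

Take $Z=0$ and $\beta=0$, and put $c=2\lambda-\eps-C\delta$. The minimum of $aV+c\,\cE(V)$ over $V>0$ is $c(1-e^{-a/c})$. Letting $R\to\infty$ and then $\eps,\delta\to0$, we obtain the inequality stated in the technical version.

\begin{lemm}\label{map}
If $\mass=0$, there is a Lipschitz map $f:M\to\CH$ such that $f_*dv_g\leq dv_{g_0}$ and $|df|_1\leq n$ almost everywhere.
\end{lemm}

\begin{proof}
The function $\psi=\sqrt{1+r^2}$ on $\CH$ has $|\nabla\psi|\leq1$ and $\nabla^2\psi>0$. For each integer $j$, let $\eta_j\geq0$ have compact support, be equal to $1$ on $B_j$, and satisfy $|\nabla\eta_j|\leq1/(2j)$. Take
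\[ Z=\kappa\eta_j\nabla\psi,\qquad\delta=\kappa/j . \]
Then $\nabla Z\geq-\delta/2$. Choose $\kappa\in(0,1]$ so small that $\int|\nabla Z|^2\leq\delta$. Next choose $R\geq j$ so large that $Z$ is supported in $B_R$, and that the term $o(1)$ of Lemma \ref{main}, with $\eps=1$, is at most $\delta$. The right side in that lemma is then at most $C\delta$.

We apply it with $\beta=0$, and with the $\Gamma$-periodic extension of $\beta=\kappa\zeta(x)\phi(q)$. Here $\zeta\in C_c(M)$ and $\phi\in C_c(\CH)$ are nonnegative, and small enough that $\zeta\phi\leq\nabla^2\psi$. This choice is admissible for large $j$. Let $t=t_j$ be small enough, for a countable dense family of test functions. The resulting pairs $(V_j,f_j)$ satisfy
\[ I(V_j)+\int\cE(V_j)\to0,\qquad\int_{\Omega_j}V_j\leq C . \]
By homogeneity and \eqref{push} they also satisfy, for all nonnegative $\zeta\leq1$ and $\phi$ with compact support,
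\begin{gather}
\limsup\int_MV_j\,\zeta\,\phi(f_j)\,(|df_j|_1-n)\leq0,\label{r1}\\
\limsup\int_MV_j\,\zeta\,\phi(f_j)\leq\int\phi\,dv_{g_0}.\label{r2}
\end{gather}
In particular $\sqrt{V_j}\to1$ in $H^1_{loc}(M)$.

Let $\Phi\in C^1_c(\CH,\RM^n)$. By \eqref{r1}, the maps $\min(V_j,1)\Phi(f_j)$ are bounded in $W^{1,1}_{loc}$. So a subsequence of $f_j$ converges almost everywhere to a map $f$ with values in the one-point compactification of $\CH$. Lower semicontinuity and \eqref{r1} give the inequality of measures
\begin{equation}\label{r3}
|d(\Phi\circ f)|_1\leq n\,\mathrm{Lip}(\Phi)\,dv_g .
\end{equation}
The end of $M$ has infinite volume, so the bound on $\int_{\Omega_j}V_j$ shows that $f$ is finite on a set of positive measure. Applying \eqref{r3} to smoothings of $(T-d(q,\cdot))_+$, with $T$ large, shows that $f$ has a finite $n$-Lipschitz representative.

For each $q$, cutting off $\log_q$ slowly gives a $1$-Lipschitz $\Phi$ whose differential at $q$ is isometric. Using a countable dense set of points $q$, we deduce from \eqref{r3} that $|df|_1\leq n$. Finally \eqref{r2} gives $f_*dv_g\leq dv_{g_0}$.
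\end{proof}

\begin{lemm}
The map $f$ of Lemma \ref{map} is an isometry onto $\CH$.
\end{lemm}

\begin{proof}
The area formula gives $|\det df|\geq1$ almost everywhere. As $|df|_1\leq n$, the differential is isometric almost everywhere, and $f$ is $1$-Lipschitz.

Fix $\eps>0$ with $(1+\eps)^n<3/2$. Suppose that $d(x,x')=2a$ and $d(f(x),f(x'))\leq\eps a$. Then two disjoint balls of radius $a$ are sent into one ball of radius $(1+\eps)a$. For small $a$ this contradicts $f_*dv_g\leq dv_{g_0}$. So $f$ is locally bi-Lipschitz, and it is open by invariance of domain.

The local inverses also have isometric differentials almost everywhere, hence $f$ is a local isometry. Since $M$ is complete, $f$ is a covering of the simply connected space $\CH$, and thus an isometry.
\end{proof}

This completes the proof of both versions of the Theorem.

\begin{proof}[Proof of the Corollary]
Write $\omega=d\alpha$ and $\omega_0=d\alpha_0$. Since $\tau>2$, radial integration from infinity gives a primitive $\gamma=O(e^{-\tau r})$ of $\omega-\omega_0$ on the end. The end is simply connected, so $\alpha-\alpha_0-\gamma$ is exact there. By Stokes' theorem,
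\[ \int_{M_r}\omega^m-\int_{B_r}\omega_0^m=\int_{\partial B_r}\gamma\wedge\sum_{k=0}^{m-1}\omega^k\wedge\omega_0^{m-1-k}=O(e^{(2m-\tau)r}). \]
Thus $\mathrm{RV}(g)=0$ and the Theorem applies. The only parallel complex structures on $\CH$ are the standard one and its opposite, and an isometry exchanges them. This settles the K\"ahler case.
\end{proof}

\end{document}
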